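# Gibbs Sparsifiers for Ferromagnets

Claude

*Autonomous unpublished manuscript*

## Abstract

In the Ising, Potts and percolation models, a weighted graph defines a Gibbs measure whose correlations are the main object of interest. Cut and spectral sparsifiers approximate the energy of every configuration, but they need not approximate these correlations. Bresler and Nagaraj [BN19] initiated the study of capturing a dense model by a sparse one. They treated the complete graph, with the error averaged over sets of spins.

We treat ferromagnets on arbitrary graphs. In near-linear time we find a reweighted subgraph with $O(n\log n/(\varepsilon\delta))$ edges that preserves **every correlation of constant order at every temperature**, up to an additive error $\varepsilon$ and a factor $e^{\pm\delta}$ in the temperature. The same holds for the random-cluster model with any fixed $q\ge1$. For the Ising model in a positive external field no change of temperature is needed, and $O(n\log^2n/\varepsilon^2)$ edges preserve all marginals of constant order.

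The algorithm repeatedly halves those edges whose endpoints are quickly joined by percolation on the other edges. Near a phase transition, correlations are too sensitive for a variance bound. We show that a slight change of temperature creates a drift that always outweighs the variance.

We also prove that our general guarantee has optimal size when $\delta=\varepsilon$, and that it cannot be obtained at near-linear size without the change of temperature.

## 1 Introduction

The ferromagnetic *Ising model* on a weighted graph $G=(V,E,w)$, with inverse temperature $\beta\ge0$ and external field $h\in\mathbb R_{\ge0}^V$, is the distribution on $\{\pm1\}^V$ given by
$$
\mu_{G,\beta}(\sigma)\ \propto\ \exp\Big(\beta\sum_{xy\in E}w_{xy}\sigma_x\sigma_y+\sum_{v\in V}h_v\sigma_v\Big).
$$
It is a basic model in statistical physics and in inference on networks. Predictions made with it depend on the correlations $\langle\sigma_A\rangle_{G,\beta}=\mathbb E\prod_{v\in A}\sigma_v$ of small sets $A$. The cost of storing or simulating it grows with the number of edges.

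Graph sparsification [BK96, ST11] reduces any graph to a near-linear number of edges while approximating all cuts. In the Ising model, the cut between the two spin classes is the interaction energy. But a small relative error in an energy of order $n$ can change probabilities exponentially. Bresler and Nagaraj [BN19] pointed out that it is unclear what sparsification says about the distribution itself. They proved that expanders approximate the moments of the complete graph on average. This leaves the general problem:

> Does every ferromagnet have a sparse reweighted subgraph with approximately the same correlations?

We allow the sparsifier a small error in the temperature, which we call *slack*. This is the error that a spectral sparsifier makes in the Gaussian free field, where it preserves variances up to a rescaling of $\beta$.

**Definition 1.1 (Gibbs sparsifier; informal).** A reweighted subgraph $H$ is an $(\varepsilon,\delta)$-Gibbs sparsifier of $G$ if, for all small sets $A$ and all $\beta\ge0$,
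$$
\langle\sigma_A\rangle_{G,e^{-\delta}\beta}-\varepsilon\ \le\ \langle\sigma_A\rangle_{H,\beta}\ \le\ \langle\sigma_A\rangle_{G,e^{\delta}\beta}+\varepsilon. \tag{1}
$$

**Gibbs sparsifiers vs spectral sparsifiers.** A spectral sparsifier can violate (1) badly. Let $H$ consist of $N$ internally disjoint $u$–$v$ paths of length $\ell=\lceil\sqrt N\rceil$, and let $G=H+uv$, with unit weights and no field. The effective resistance between $u$ and $v$ in $H$ is $\ell/N$, so $H$ is a $(1+o(1))$-spectral sparsifier of $G$. Yet for every fixed $\beta>0$,
$$
\langle\sigma_u\sigma_v\rangle_{G,\beta}\ge\tanh\beta,\qquad\text{while}\qquad \langle\sigma_u\sigma_v\rangle_{H,\beta}\le N\tanh^\ell\beta\to0 .
$$
Sampling by effective resistance [SS11] discards $uv$ with probability $1-o(1)$. A different notion of importance is needed, and our main result is that a suitable one exists.

**Theorem 1.2 (follows from Theorem 4.1).** *Let $G$ have $n$ vertices and $m$ edges, let $k\ge1$, and let $\varepsilon,\delta\in(0,1/2]$. In expected time $O(km\log^2n)$ one can compute a reweighted subgraph $H$ with $O(kn\log n/(\varepsilon\delta))$ edges such that, for any fixed field $h\ge0$, with probability at least $1-1/n$, inequality (1) holds for **all** sets of at most $k$ spins and **all** $\beta\ge0$ simultaneously.*

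Nothing is assumed about degrees, expansion, weights or mixing, and critical temperatures are included. The algorithm does not need to know $\beta$ or $h$. The theorem extends to the Potts model and to percolation.

**External fields.** If every spin has a field bounded away from zero, the slack can be removed.

**Theorem 1.3 (informal version of Theorem 4.2).** *For constant $k$ and fields $h_v=\Omega(1)$, a reweighted subgraph with $O(n\log^2n/\varepsilon^2)$ edges preserves the joint law of every $k$ spins to total variation distance $\varepsilon$, at every temperature.*

**Lower bounds.** Our general theorem covers every monotone function of the random clusters, and it continues to hold when other interactions are added to both graphs. In that generality the size and the slack are both necessary.

**Theorem 1.4 (informal version of Theorems 4.3 and 4.4).** *For $\delta=\varepsilon$, the general guarantee requires $\Omega(n\log n/\varepsilon^2)$ edges. For percolation and $\delta=0$, it requires $\Omega(n^{3/2})$ edges.*

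We do not decide whether slack is necessary for Ising correlations in zero field. Couplings of mixed signs are outside the scope of our method.

### 1.1 Related Work

The closest work is [BN19]. It shows that $d$-regular near-Ramanujan graphs approximate the $k$th moments of the Curie–Weiss model within $kC(\beta)/\sqrt d$, on average over $k$-sets. It also compares general models under a Dobrushin-type condition. Reinert and Ross [RR19] and He and Lok [HL24] prove related comparisons using contraction of the Glauber dynamics.

At the other extreme, Feng, Guo and Zhang [FGZ26] consider zero-field models whose couplings all equal a positive constant. They contract highly connected subgraphs, which leaves $O(n\log n)$ edges at a small cost in total variation. As they note, the argument does not apply to couplings of order $1/n$. Our treatment of large couplings uses domination by percolation, as theirs does. We know of no earlier result for general graphs between these two regimes.

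Other results preserve energies or free energies [BM17, BBP26], which does not control individual correlations. Maximum-entropy fitting [DPS07] can match given moments with few terms. However, it takes the moments as input, works at one temperature, and may couple any pair with either sign. Sparsification for epidemics and network reliability has been studied experimentally [MSM22, PPPB18].

**Sampling techniques.** Repeatedly sampling outside a protected subgraph goes back to Koutis [Kou14]. Kapralov, Makarov, Silwal, Sohler and Tardos [KMSST22] preserve a non-linear quantity, the number of constant-size motifs crossing a cut, by keeping critical edges, sampling the others at a constant rate, and analyzing each round with an edge-exposure martingale. We use this scheme. Our count of critical edges is a weighted form of the sampling lemma of Karger, Klein and Tarjan [KKT95].

## 2 Technical Overview

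We describe the ideas for a single correlation $\langle\sigma_u\sigma_v\rangle$. It equals the probability that $u$ and $v$ are connected in the random-cluster model, so it is nondecreasing in every coupling.

**Concentration from a variance bound?** Suppose that we delete or double each edge according to a fair coin, one edge at a time. Let $y_e$ be the resulting change in the correlation, and suppose that $|y_e|\le\eta$ for all $e$. The total variance is then at most $\eta\sum_e|y_e|$. The sum behaves like the derivative of the correlation in $\log\beta$, and near a phase transition this can be a power of $n$. In addition, the correlation is a ratio of two polynomials of unbounded degree, so the process is not a martingale.

### 2.1 Sparsification based on connection times

Both problems disappear if a surviving edge is multiplied by $2e^\delta$ instead of $2$. By monotonicity, each step then has a positive drift of order $\delta|y_e|$, against a variance of at most $\eta|y_e|$. The process loses $\varepsilon$ with probability only $e^{-\Omega(\varepsilon\delta/\eta)}$, however large $\sum_e|y_e|$ is. The factor $2e^{-\delta}$ gives the opposite inequality.

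It remains to make the steps small. The influence of an edge is at most the probability that its endpoints are disconnected without it. We protect a random half $K$ of the edges, and we sample an edge $e$ only if percolation on $K$ is likely to join its endpoints by time $\eta/w_e$. This test does not depend on $\beta$, and only $O(n/\eta)$ edges outside $K$ fail it. With $\eta=\Theta(n/m)$, each round removes a constant fraction of the edges, and the errors form a geometric series.

### 2.2 Sparsification without slack

Slack is harmless when correlations are Lipschitz in $\log\beta$. We bound their derivative by a difference of entropies, and that difference by $O(\log n)$ times the susceptibility. In a positive field the susceptibility is bounded on every graph.

### 2.3 Overview of Lower Bounds

In a graph of large girth at high temperature, a correlation measures the weight from a vertex to a chosen subset of its neighbors. Estimating these weights with failure probability $n^{-k}$ requires degree $\Omega(k\log n/\varepsilon^2)$.

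For the slack, we use the expected number of percolation clusters. In the subcritical complete graph it is linear in $\beta$ up to $O(1)$. In a graph with $m$ edges it must bend by $\Omega(n^2/m)$.

## 3 Preliminaries

Throughout, $G=(V,E,w)$ is undirected, with positive weights, $n\ge2$ vertices and $m$ edges. A *reweighted subgraph* has a subset of the edges, with new positive weights. Running times count arithmetic operations and samples of exponential random variables at unit cost.

**Definition 3.1 (Random-cluster model).** Fix $q\ge1$, and let $\Gamma$ be a finite multigraph with couplings $t_e\in[0,\infty]$. The measure $\phi_\Gamma$ gives a set $\omega$ of *open* edges probability proportional to
$$
q^{c(\omega)}\prod_{e\in\omega}(e^{t_e}-1),
$$
where $c(\omega)$ is the number of connected components, or *clusters*. An edge with infinite coupling is always open.

We write $\beta G$ for $G$ with couplings $\beta w_e$, and $\Gamma+\Gamma'$ for the disjoint union of two edge sets. Replacing parallel edges by one edge with the sum of their couplings does not change the law of the clusters. We therefore assume that $G$ is simple.

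**Definition 3.2 (Observable).** An *observable* is a function $f$ from partitions of the vertex set to $[0,1]$ that does not decrease when two parts are merged. Its expectation on the clusters of $\phi_\Gamma$ is $\langle f\rangle_\Gamma$.

Given all other edges, $e$ is open with probability $1-e^{-t_e}$ if its endpoints are connected. Otherwise it is open with probability $(e^{t_e}-1)/(e^{t_e}-1+q)\ge1-e^{-t_e/q}$. Holley's theorem gives the following standard comparisons [Gri06, Chapters 2–3].

**Fact 3.3.** *(a) $\langle f\rangle_\Gamma$ is nondecreasing in every coupling. (b) $\phi_\Gamma$ lies stochastically between the independent percolations with edge probabilities $1-e^{-t_e/q}$ and $1-e^{-t_e}$.*

**Fact 3.4 (Edwards–Sokal coupling [ES88]).** *Let $q=2$, and let $B_h$ join a new vertex $o$ to each $v\in V$ with coupling $2h_v$. Sample from $\phi_{2\beta G+B_h}$. Give the cluster of $o$ spin $+1$, and give every other cluster an independent uniform spin. The spins on $V$ have law $\mu_{G,\beta}$.*

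Thus $\langle\sigma_A\rangle$ is the probability that every cluster not containing $o$ meets $A$ in an even number of vertices. The probability $p_A$ that all spins in $A$ are $+1$ is the expectation of $2^{-j}$, where $j$ counts the clusters that meet $A$ and avoid $o$. Both are expectations of observables. So are the probability that two Potts spins agree and the probability that some cluster has at least $s$ vertices.

**Definition 3.5 (Gibbs sparsifier).** A *background* is any graph $B$ with couplings, possibly on additional vertices. A weighted graph $H$ on $V$ *$(\varepsilon,\delta)$-preserves* $(f,B)$ if, for all $\beta\ge0$,
$$
\langle f\rangle_{e^{-\delta}\beta G+B}-\varepsilon\ \le\ \langle f\rangle_{\beta H+B}\ \le\ \langle f\rangle_{e^{\delta}\beta G+B}+\varepsilon .
$$
A random reweighted subgraph is an *$(\varepsilon,\delta,\gamma)$-Gibbs sparsifier* if it $(\varepsilon,\delta)$-preserves each fixed pair $(f,B)$ with probability at least $1-\gamma$.

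### 3.1 Connection Times

**Definition 3.6 (Connection time).** Let $K\subseteq E$. Each edge of $K$ rings at the times of an independent Poisson process whose rate is its weight. For $e\in E\setminus K$, the *connection time* $T_K(e)$ is the first time at which the endpoints of $e$ are joined by edges that have rung. We call $e$ *$\eta$-safe* for $K$ if $\Pr[T_K(e)>\eta/w_e]\le1/2$.

**Lemma 3.7.** *If $e=xy$ is $\eta$-safe for $K$ and $\Gamma$ contains $\beta K$, then $\phi_\Gamma(x\not\leftrightarrow y)\le2\cdot2^{-\beta w_e/(q\eta)}$.*

*Proof.* By Fact 3.3(b), the probability is at most $\Pr[T_K(e)>\beta/q]$. The interval $[0,\beta/q]$ contains $\lfloor\beta w_e/(q\eta)\rfloor$ disjoint intervals of length $\eta/w_e$. Independently, the rings in each of them join $x$ to $y$ with probability at least $1/2$. ∎

## 4 Main Results

We begin with the general upper bound.

**Theorem 4.1.** *Let $q\ge1$ and $\varepsilon,\delta,\gamma\in(0,1/2]$. Every weighted graph has an $(\varepsilon,\delta,\gamma)$-Gibbs sparsifier with*
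$$
O\!\left(\frac{q\,n\log(n/\gamma)}{\varepsilon\delta}\right)
$$
*edges. It can be sampled in expected time $O(m\log n\log(n/\gamma))$.*

Theorem 1.2 follows from Fact 3.4 by taking $\gamma=n^{-k-1}$ and a union bound over the at most $n^k$ nonempty sets $A$.

The slack affects few temperatures. Let $\Phi(\beta)$ and $\Psi(\beta)$ be the expectations of a preserved observable in $G$ and $H$. Then $|\Psi(\beta)-\Phi(\beta)|\le\varepsilon+\Phi(e^\delta\beta)-\Phi(e^{-\delta}\beta)$. The difference $\Phi(e^\delta\beta)-\Phi(e^{-\delta}\beta)$ has integral at most $2\delta$ with respect to $d\beta/\beta$. In a field we get a bound at every temperature.

**Theorem 4.2.** *Let $k\ge1$ and $\varepsilon\in(0,1/2]$, and suppose that $h_v\ge h_0$ for all $v$, where $h_0\in(0,1]$. In expected time $O(km\log^2n)$ one can compute a reweighted subgraph $H$ with*
$$
O\!\left(\frac{9^kk^2\,n\log^2n}{h_0\,\varepsilon^2}\right)
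$$
*edges such that the following holds with probability at least $1-1/n$. For all $\beta\ge0$ and all $|A|\le k$, the marginals of $\mu_{G,\beta}$ and $\mu_{H,\beta}$ on $A$ are within total variation distance $\varepsilon$.*

Finally, we state the lower bounds.

**Theorem 4.3.** *For every $q\ge1$ there are $c,\varepsilon_0>0$ such that the following holds for all $0<\varepsilon\le\varepsilon_0$, all $k\ge2$ and all sufficiently large even $n$. There is an $n$-vertex graph for which every $(\varepsilon,\varepsilon,n^{-k})$-Gibbs sparsifier has at least $ckn\ln n/\varepsilon^2$ edges with probability at least $1/2$.*

**Theorem 4.4.** *Let $q=1$, let $G$ be the complete graph with weights $1/n$, and let $f_s$ indicate that there are at most $s$ clusters. There is $\delta_0>0$ such that, for $0\le\delta\le\delta_0$ and large $n$, every weighted graph that $(1/4,\delta)$-preserves $(f_s,\emptyset)$ for all $s$ has $\Omega(\min\{n/\delta,\ n^{3/2}\})$ edges.*

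Section 5 analyzes one round of the algorithm, and Section 6 iterates it to prove Theorem 4.1. Section 7 proves Theorem 4.2. Section 8 proves the lower bounds.

## 5 Overview and analysis of THIN

The procedure THIN removes a constant fraction of the edges in expectation. In this section $G$ is its input, $m$ is the current number of edges, and $\Lambda\ge\max\{1,\ln n\}$ is a parameter with $m\ge800n\Lambda$.

> **Algorithm 1: THIN$(G,\Lambda)$**
> 1. Set $\eta=128n/m$. Put each edge in $K$ independently with probability $1/2$.
> 2. Run $R=\lceil800\Lambda\rceil$ independent simulations of the clocks on $K$.
> 3. Let $F$ be the set of edges $e\notin K$ with $T_K(e)\le\eta/w_e$ in at least $5R/8$ simulations.
> 4. If $|F|<m/4$, return $G$.
> 5. Independently for each $e\in F$, delete $e$ with probability $1/2$ and double its weight otherwise. Return the resulting graph $G'$.

A call is *active* if it reaches step 5.

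### 5.1 Analysis of $F$

Call an edge $e\notin K$ *critical* if $\Pr[T_K(e)>\eta/w_e]>1/4$, where the probability is over the clocks.

**Lemma 5.1.** *The expected number of critical edges is at most $8n/\eta=m/16$.*

*Proof.* Give every edge of $G$ a first ringing time $\xi_e$, exponential with rate $w_e$. Let $S_e=T_{K\setminus\{e\}}(e)$. This variable is independent of $\xi_e$ and of whether $e\in K$. Let $\pi_e=\Pr[S_e>\eta/w_e]$, over both $K$ and the clocks.

If $e\in K$ and $\xi_e\le\eta/w_e<S_e$, then $e$ lies in the minimum spanning forest of $K$ with respect to $\xi$. Hence
$$
\sum_e\tfrac12(1-e^{-\eta})\,\pi_e\le n .
$$
By Markov's inequality, $e$ is outside $K$ and critical with probability at most $\frac12\cdot4\pi_e$. Summing over $e$ gives at most $4n/(1-e^{-\eta})\le8n/\eta$, since $\eta\le1$. ∎

**Lemma 5.2.** *In a call to THIN:*

*(a) every edge of $F$ is $\eta$-safe for $K$, except with probability $n^2e^{-25\Lambda}$;*

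*(b) the expected number of deleted edges is at least $m/40$;*

*(c) an active call deletes at least $m/16$ edges, except with probability $e^{-25\Lambda}$.*

*Proof.* Fix $K$. By Hoeffding's inequality, an edge that is not safe enters $F$ with probability at most $e^{-R/32}\le e^{-25\Lambda}$. This gives (a).

Likewise, a non-critical edge outside $K$ misses $F$ with probability at most $e^{-25\Lambda}$. By Lemma 5.1, $\mathbb E|F|\ge m/2-m/16-me^{-25}\ge0.4m$. Since $|F|\le m$, the call is active with probability at least $1/5$. An active call deletes at least $m/8$ edges in expectation, which gives (b).

In an active call, Hoeffding's inequality bounds the probability of deleting fewer than $|F|/4$ edges by $e^{-|F|/8}\le e^{-m/32}$. This gives (c). ∎

### 5.2 Correctness of THIN

We first describe how an observable depends on a single coupling.

**Lemma 5.3.** *Let $\Gamma_t$ be $\Gamma$ with an additional edge $e=xy$ of coupling $t$. Put $\rho=\phi_\Gamma(x\not\leftrightarrow y)$ and $a=1-\rho+\rho/q$. For every observable $f$ there is $\Delta\in[0,\rho]$ such that, for all finite $t$,*
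$$
\langle f\rangle_{\Gamma_t}=\langle f\rangle_\Gamma+\Delta\,\psi(t),\qquad \psi(t)=\frac{a(e^t-1)}{1+a(e^t-1)} .
$$
*Moreover, $\psi(t)$ is the probability that $e$ is open, and $ae^{-t}\le\psi'(t)\le ae^t$.*

*Proof.* Opening $e$ multiplies the weight of a configuration of $\Gamma$ by $e^t-1$ if $x\leftrightarrow y$, and by $(e^t-1)/q$ otherwise. So $e$ is open with probability $\psi(t)$.

Given that $e$ is closed, the clusters have their law under $\phi_\Gamma$. Given that $e$ is open, they have a law $\nu$ that does not depend on $t$. This proves the formula with $\Delta=\nu(f)-\langle f\rangle_\Gamma$, and $\Delta\ge0$ by Fact 3.3(a).

On partitions where $x$ and $y$ lie together, $\nu$ is at least $1/a\ge1$ times the law under $\phi_\Gamma$. The two laws therefore share mass at least $1-\rho$, so $\Delta\le\rho$.

Finally, $\psi'(t)=ae^t/(1+a(e^t-1))^2$, and $1\le1+a(e^t-1)\le e^t$. ∎

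The next lemma is the core of the analysis.

**Lemma 5.4.** *Fix $K$ and $F$, and suppose that every edge of $F$ is $\eta$-safe for $K$. Let $\varepsilon,\delta\in(0,1/10]$ satisfy $\varepsilon\delta\ge200q\eta\Lambda$. For fixed $f$, $B$ and $\beta$, each of the inequalities*
$$
\langle f\rangle_{e^{\delta}\beta G'+B}\ge\langle f\rangle_{\beta G+B}-\varepsilon,
\qquad
\langle f\rangle_{e^{-\delta}\beta G'+B}\le\langle f\rangle_{\beta G+B}+\varepsilon
$$
*fails with probability at most $e^{-25\Lambda}$ over the coins of step 5.*

*Proof.* Take $s=+1$ for the first inequality and $s=-1$ for the second. Start from $\beta G+B$ and reveal the coins of $F$ one at a time. When the coin of $e$ is revealed, replace its coupling $t=\beta w_e$ by $0$ if $e$ is deleted, and by $2e^{s\delta}t$ otherwise. Let $X_i$ be $s$ times the expectation of $f$ after $i$ steps.

The final graph agrees with $e^{s\delta}\beta G'+B$, except that the edges of $E\setminus F$ have not been multiplied by $e^{s\delta}$. By Fact 3.3(a), it suffices to prove $X_{|F|}\ge X_0-\varepsilon$.

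Consider the step for $e$, conditioned on the earlier coins. Apply Lemma 5.3 to the current graph without $e$. This graph contains $\beta K$, so Lemma 3.7 gives
$$
\Delta\le\rho\le2\cdot2^{-t/(q\eta)}. \tag{2}
$$
Call $e$ *heavy* if $t>\delta/10$, and *light* otherwise.

*Heavy edges.* Here $t/(q\eta)\ge20\Lambda/\varepsilon\ge10\Lambda+10/\varepsilon$. Each such step changes $X$ by at most $\Delta\le2n^{-6}\cdot\varepsilon/10$. There are at most $n^2$ of them, so together they change $X$ by at most $\varepsilon/2$.

*Light edges.* Now $2e^\delta t\le\delta/4$, and on $[0,\delta/4]$ we have $ae^{-\delta/4}\le\psi'\le ae^{\delta/4}$. One outcome of the coin lowers $X$ by some $y\ge0$, and the other raises it by some $z\ge0$.

- If $s=+1$, deletion lowers $X$. We have $y\le\Delta at\,e^{\delta/4}$ and $z\ge\Delta at\,(2e^\delta-1)e^{-\delta/4}$. Also $2e^\delta-1\ge1+2\delta\ge e^{1.8\delta}$.
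- If $s=-1$, survival lowers $X$. We have $y\le\Delta at\,(2e^{-\delta}-1)e^{\delta/4}$ and $z\ge\Delta at\,e^{-\delta/4}$. Also $0<2e^{-\delta}-1\le e^{-2\delta}$.

In both cases $z\ge(1+\delta)y$. By (2) and the bound $u2^{-u}\le0.54$ for $u\ge0$, we also have $y\le e^{\delta/4}t\rho\le2q\eta$.

Let $\lambda=\delta/(4q\eta)$, so that $\lambda y\le\delta/2$. Using $\cosh u\le e^{u^2/2}$, the conditional expectation of $e^{-\lambda(X_i-X_{i-1})}$ is at most
$$
\frac{e^{\lambda y}+e^{-(1+\delta)\lambda y}}2
=e^{-\delta\lambda y/2}\cosh\big((1+\tfrac\delta2)\lambda y\big)
\le\exp\Big(\tfrac{\lambda y}2\big((1+\tfrac\delta2)^2\lambda y-\delta\big)\Big)\le1 .
$$
If $Y$ is the sum of the increments over light edges, it follows that $\mathbb Ee^{-\lambda Y}\le1$. Hence
$$
\Pr[Y<-\varepsilon/2]\le e^{-\varepsilon\delta/(8q\eta)}\le e^{-25\Lambda}. \qquad ∎
$$

### 5.3 Runtime of THIN

One simulation needs only the first ringing times. The connection time of a pair is the largest ringing time on the path between them in the minimum spanning forest. Kruskal's algorithm and path-maximum queries find all these values in time $O(m\log n)$. A call therefore takes time $O(\Lambda m\log n)$.

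## 6 Analysis of GIBBSSPARSIFICATION

> **Algorithm 2: GIBBSSPARSIFICATION$(G,q,\varepsilon,\delta,\gamma)$**
> 1. Set $\Lambda=\ln(n/\gamma)$, $M=2^{27}qn\Lambda/(\varepsilon\delta)$ and $H=G$.
> 2. While $H$ has more than $M$ edges, replace $H$ by THIN$(H,\Lambda)$.
> 3. Return $H$.

*Proof of Theorem 4.1.* The output has at most $M$ edges. If $m\le M$ there is nothing to prove. Otherwise $M<n^2/2$, which implies $\Lambda\ge1$ and $1/\varepsilon\le n$.

Let $m_i$ be the number of edges at call $i$. By Lemma 5.2(b), $\mathbb E\sum_im_i\le40m$. This gives the running time, and it bounds the expected number of calls by $20n^2$.

*A net of temperatures.* Fix $(f,B)$. The function $\Phi(\beta)=\langle f\rangle_{\beta G+B}$ is continuous and nondecreasing. Choose $0=\beta_0<\dots<\beta_r$ with $\Phi(\beta_j)=\Phi(0)+j\varepsilon/2$ and $r$ as large as possible. Then $r\le2/\varepsilon$ and $\sup\Phi\le\Phi(\beta_r)+\varepsilon/2$.

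*One call.* For call $i$ put
$$
\theta_i=\sqrt{M/m_i}<1,\qquad\varepsilon_i=\varepsilon\theta_i/64,\qquad\delta_i=\delta\theta_i/64 .
$$
With $\eta_i=128n/m_i$ we have $\varepsilon_i\delta_i=256q\eta_i\Lambda$, as Lemma 5.4 requires. Let $D_i$ be the sum of $\delta_{i'}$ over the earlier active calls. It is determined before call $i$.

If the call is active, apply Lemma 5.4 to the current graph with parameters $\varepsilon_i,\delta_i$. For each $j\ge1$, use its first inequality at $e^{D_i}\beta_j$ and its second at $e^{-D_i}\beta_j$. Say that the call *fails* if one of these inequalities is false, or if the conclusion of Lemma 5.2(a) or (c) is false. Given the past, a call fails with probability at most
$$
(n^2+1+2r)\,e^{-25\Lambda}\le3n^2e^{-25\Lambda}.
$$
So some call fails with probability at most $60n^4(\gamma/n)^{25}\le\gamma$.

*All calls.* Suppose that no call fails. Each active call multiplies the number of edges by at most $15/16$. The sum of $\theta_i$ over active calls is then at most $1/(1-\sqrt{15/16})<32$. The $\varepsilon_i$ therefore sum to at most $\varepsilon/2$, and the $\delta_i$ to at most $\delta/2$.

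Let $\Psi(\beta)=\langle f\rangle_{\beta H+B}$ for the output $H$. Chaining the inequalities and using monotonicity gives, for every $j$,
$$
\Psi(e^\delta\beta_j)\ge\Phi(\beta_j)-\varepsilon/2,\qquad\Psi(e^{-\delta}\beta_j)\le\Phi(\beta_j)+\varepsilon/2 .
$$

Given any $\beta$, take the largest $j$ with $\beta_j\le\beta$. Then $\Psi(e^\delta\beta)\ge\Phi(\beta_j)-\varepsilon/2\ge\Phi(\beta)-\varepsilon$. If $j<r$, we also have $\Psi(e^{-\delta}\beta)\le\Phi(\beta_{j+1})+\varepsilon/2\le\Phi(\beta)+\varepsilon$. If $j=r$, we use instead that $\Psi\le\sup\Phi$, which holds because $H$ is a reweighted subgraph of $G$.

Rescaling $\beta$ turns these two inequalities into those of Definition 3.5. ∎

## 7 Sparsification without slack

In this section $\mu=\mu_{G,\beta}$ is an Ising measure with field $h\ge0$. Its *susceptibility* is $\chi=\max_u\sum_v\operatorname{Cov}(\sigma_u,\sigma_v)$. We use two classical inequalities.

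- **FKG [FKG71].** Nondecreasing functions of $\sigma$ have nonnegative covariance.
- **GHS [GHS70].** For $h\ge0$, all second derivatives of $\langle\sigma_u\rangle$ in the fields are nonpositive.

Recall that $p_A$ is the probability that all spins in $A$ are $+1$. The proof below uses the standard bound on an entropy difference by a coupling (see [PW16]).

**Lemma 7.1.** *For every set $A$, we have $\displaystyle\beta\,\frac{dp_A}{d\beta}\le1+\frac{|A|}4\,\chi\ln(en)$.*

*Proof.* Let $\mathbf 1_A$ indicate that all spins in $A$ are $+1$, and let $\mu_A$ be $\mu$ conditioned on this event. Write $\mathcal E=\sum w_{xy}\sigma_x\sigma_y$ and $\mathcal F=\sum h_v\sigma_v$. Differentiating gives
$$
\beta\,\frac{dp_A}{d\beta}=p_A\,\beta\,(\mathbb E_{\mu_A}\mathcal E-\mathbb E_\mu\mathcal E).
$$

Both measures are proportional to $e^{\beta\mathcal E+\mathcal F}$ on their supports, and their normalizing constants differ by the factor $p_A$. Writing $S$ for entropy, we get
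$$
\beta(\mathbb E_{\mu_A}\mathcal E-\mathbb E_\mu\mathcal E)=S(\mu)-S(\mu_A)+\ln p_A-(\mathbb E_{\mu_A}\mathcal F-\mathbb E_\mu\mathcal F)\le S(\mu)-S(\mu_A).
$$
The inequality holds because $\mu_A$ stochastically dominates $\mu$, by FKG.

Couple $\sigma\sim\mu$ and $\sigma'\sim\mu_A$ so that $\sigma\le\sigma'$. They differ at $v$ with probability $d_v=\operatorname{Cov}(\mathbf 1_A,\sigma_v)/(2p_A)$. Since $\sigma$ is determined by $\sigma'$ and the set of disagreements,
$$
S(\mu)-S(\mu_A)\le\sum_vd_v\ln\frac e{d_v}\le1+\ln(en)\sum_vd_v .
$$
The last step uses $d\ln(1/(nd))\le1/n$.

Finally, $\frac12\sum_{u\in A}\sigma_u-\mathbf 1_A$ is nondecreasing. By FKG, $\sum_v\operatorname{Cov}(\mathbf 1_A,\sigma_v)\le|A|\chi/2$. Combining these bounds proves the lemma. ∎

*Proof of Theorem 4.2.* By GHS, the magnetization $\langle\sigma_u\rangle$ in the field $sh$ is a concave function of $s\ge0$, and it vanishes at $s=0$. Its derivative at $s=1$ is therefore at most its value there:
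$$
\sum_vh_v\operatorname{Cov}(\sigma_u,\sigma_v)\le\langle\sigma_u\rangle\le1 .
$$
The covariances are nonnegative, so $\chi\le1/h_0$ at every $\beta$. By Lemma 7.1, for $|A|\le k$ the nondecreasing function $p_A$ is $L$-Lipschitz in $\ln\beta$, where $L=1+k\ln(en)/(4h_0)$.

Apply Theorem 4.1 with $q=2$, error $\varepsilon'=3^{-k}\varepsilon$, slack $\varepsilon'/L$ and $\gamma=n^{-k-1}$. This gives the stated size and running time. With probability at least $1-1/n$, every $p_A$ with $|A|\le k$ differs between $G$ and $H$ by at most $2\varepsilon'$, at every $\beta$.

By inclusion–exclusion, the probabilities of the spin patterns on $A$ are signed sums of values $p_{A'}$ with $A'\subseteq A$. These sums have at most $3^k$ terms in total. The total variation distance is thus at most $\frac12\cdot3^k\cdot2\varepsilon'=\varepsilon$. ∎

The same proof works in zero field, in the interior of any range of temperatures on which $\chi$ is bounded. That bound then replaces $1/h_0$.

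## 8 Lower Bounds

### 8.1 Proof of Theorem 4.3

Constants in this proof depend only on $q$. We use two known results.

- **Girth [ErS63].** For every even $n\ge4d^g$ there is a $d$-regular graph on $n$ vertices with girth at least $g$.
- **Binomial tails [MV08, Proposition 7.3.2].** If $N$ is even and $s\le N/8$ is a nonnegative integer, then $\Pr[\mathrm{Bin}(N,\frac12)\ge N/2+s]\ge\frac1{15}e^{-16s^2/N}$.

Let $d$ be the largest multiple of $4$ that is at most $c'k\ln n/\varepsilon^2$, where $c'>0$ is chosen below. Let $G$ be a $d$-regular graph with unit weights and girth at least $g=\lceil\log_2(1/\varepsilon)\rceil+2$. It exists when $n$ is large and even.

For a vertex $u$ and a set $U\not\ni u$, the *test* $(u,U)$ is the following pair $(f,B)$. The background joins the vertices of $U$ by infinite couplings, and $f$ indicates $u\leftrightarrow U$. A graph *passes* the test if it $(\varepsilon,\varepsilon)$-preserves this pair.

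Let $\vartheta(t)=(e^t-1)/(e^t-1+q)$. Suppose that two vertices are connected with probability $\vartheta(J)$, and that we add an edge of coupling $t$ between them. By Lemma 5.3 they are then disconnected with probability $\rho(1-\psi(t))$, where $\rho=1-\vartheta(J)$. Simplifying, they are connected with probability $\vartheta(J+t)$.

In particular, the test $(u,V\setminus\{u\})$ at $\beta=1/d$ requires the weighted degree $d_H(u)$ to satisfy $\vartheta(d_H(u)/d)\le\vartheta(e^\varepsilon)+\varepsilon$. For small $\varepsilon$, this forces $d_H(u)\le2d$.

**Claim 8.1.** *There is a constant $C$ with the following property. Suppose that a reweighted subgraph $H$ has all weighted degrees at most $2d$, and that it passes the test $(u,U)$ for a set $U$ of neighbors of $u$ in $G$. Then the total weight $w_H(u,U)$ from $u$ to $U$ is within $C\varepsilon d$ of $|U|$.*

*Proof.* Take $\beta=1/(8d)$. In $\beta H$ and in $e^{\pm\varepsilon}\beta G$, the couplings at each vertex sum to at most $1/4$.

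Remove the edges between $u$ and $U$. A remaining path from $u$ to its first vertex in $U$ closes a cycle of $G$, so it has length at least $g-1$. By Fact 3.3(b), $u\leftrightarrow U$ now has probability at most $\sum_{\ell\ge g-1}4^{-\ell}\le\varepsilon$. This equals $\vartheta(J)$ for some $J=O(\varepsilon)$.

Restoring the removed edges, the three expectations in Definition 3.5 are $\vartheta(\beta w_H(u,U)+O(\varepsilon))$ and $\vartheta(e^{\pm\varepsilon}\beta|U|+O(\varepsilon))$. The arguments lie in $[0,1]$, where $\vartheta'$ is between two positive constants. The claim follows. ∎

Suppose that an $(\varepsilon,\varepsilon,n^{-k})$-Gibbs sparsifier has at most $nd/4$ edges with probability more than $1/2$. Then with probability at least $1/2-n^{1-k}\ge1/4$, it also has all weighted degrees at most $2d$. Fix such an outcome $H$. Some vertex $u$ has a set $Z$ of $N=d/2$ neighbors in $G$ that are not its neighbors in $H$.

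Let $U$ be a uniformly random subset of the neighbors of $u$ in $G$. Then
$$
w_H(u,U)-|U|=Y-|U\cap Z|,
$$
where $Y$ is independent of $U\cap Z$. Put $s=\lfloor C\varepsilon d\rfloor+1$, which is at most $\min\{N/8,\,2C\varepsilon d\}$ for small $\varepsilon$ and large $n$.

Given $Y$, use the upper or lower binomial tail according to whether $Y\le N/2$. By Claim 8.1, the test $(u,U)$ fails with probability at least
$$
\tfrac1{15}e^{-128C^2\varepsilon^2d}\ge\tfrac1{15}n^{-k/4},
$$
where we take $c'=1/(512C^2)$.

Now choose $u$ uniformly at random, independently of $H$, and then choose $U$. The test fails with probability at least $n^{-1-k/4}/60>n^{-k}$. So some fixed test fails with probability more than $n^{-k}$, a contradiction. ∎

### 8.2 Proof of Theorem 4.4

For $q=1$, edges are open independently with probabilities $1-e^{-\beta w_e}$. Let $r_G(\beta)$ and $r_H(\beta)$ be the expectations of the rank $n-c(\omega)$ in $\beta G$ and $\beta H$. Let $m$ be the number of edges of $H$.

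For $\beta\le0.9$, the complete graph has $\beta n/2+O(1)$ open edges and $O(1)$ open cycles in expectation. Hence $r_G(\beta)=\beta n/2+O(1)$.

In any $n$-vertex graph, the Efron–Stein inequality bounds the variance of the rank by the expected number of open bridges, which is at most $n$. So the rank is within $2\sqrt n$ of its mean with probability at least $3/4$. If two means differ by more than $4\sqrt n$, the expectations of some $f_s$ differ by at least $1/2$. The hypothesis therefore gives
$$
r_H(\beta)=\beta n/2+O(\zeta)\quad\text{for }0\le\beta\le3/4,\qquad\text{where }\zeta=\delta n+\sqrt n .
$$

Couple all values of $\beta$ by Poisson clocks. The rank increases exactly when an edge with disconnected endpoints rings. Thus
$$
r_H'(\beta)=\sum_ea_e(\beta),\qquad a_{xy}(\beta)=w_{xy}\Pr\nolimits_\beta[x\not\leftrightarrow y].
$$
Each $a_e$ is nonincreasing, so $r_H$ is concave. Comparing with its chords over $[0,1/4]$ and $[1/2,3/4]$ gives
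$$
n/2-O(\zeta)\le r_H'(1/2)\le r_H'(1/4)\le n/2+O(\zeta).
$$

For small $\delta_0$ and large $n$, it follows that $\sum_ea_e(1/4)\ge n/3$ and that $m\ge r_H(3/4)\ge n/4$. The edges with $a_e(1/4)>n/(6m)$ contribute at least $n/6$ to this sum. Each of them has $w_e>n/(6m)$.

The endpoints of $e$ can stay disconnected only if $e$ does not ring, so $a_e(1/2)\le e^{-w_e/4}a_e(1/4)$. Therefore
$$
O(\zeta)\ \ge\ r_H'(1/4)-r_H'(1/2)\ \ge\ \frac n6\big(1-e^{-n/(24m)}\big)\ \ge\ \frac{n^2}{288\,m}.
$$
Hence $m=\Omega(n^2/\zeta)=\Omega(\min\{n/\delta,\ n^{3/2}\})$. ∎
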